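\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\ch}{\mathscr{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\chat}{\hat{c}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title[A quantum ADE Witten conjecture]{$W$-algebras, Hodge integrals and a quantum form of Witten's ADE conjecture}
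\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fan, Jarvis and Ruan proved that the intersection theory of a simple singularity is governed by a Drinfeld--Sokolov hierarchy. We quantize this theorem. For every ADE singularity, the linear Hodge integrals of the virtual class over double ramification cycles generate exactly a contraction of the Feigin--Frenkel integrals of motion of the corresponding $W$-algebra. The top Hodge class gives the classical theorem.

We also treat invertible singularities of arbitrary central charge. Up to canonical transformations and a rescaling, the principal hierarchy of the mirror singularity has only one homogeneous quantum deformation satisfying the string equation, and it is the one given by FJRW theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Witten--Kontsevich theorem, intersection numbers on the moduli space of curves obey the KdV hierarchy. Witten predicted an analogue for each simply-laced Lie algebra. Faber, Shadrin and Zvonkine \cite{FSZ} settled type $A$. Fan, Jarvis and Ruan \cite{FJR} then attached a cohomological field theory $\Lambda^{W,G}$, now called FJRW theory, to every nondegenerate quasi-homogeneous polynomial $W$ with an admissible group $G$. Their main theorem, completed for $D_4$ in \cite{FFJMR}, concerns the following pairs.
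\[
\begin{array}{c|c|c|c|c}
W & A_n,\ E_6,\ E_7,\ E_8 & D_n\ (n\text{ even}) & D_n & x^{n-1}y+y^2\\
\hline
G & \langle J\rangle & \langle J\rangle & G_W & G_W\\
\hline
\g & \text{type of }W & D_n & A_{2n-3} & D_n
\end{array}
\]
We call these the \emph{simple pairs of type $\g$}. The theorem says that the Frobenius manifold of such a pair is Saito's Frobenius manifold of type $\g$, and that its total potential is a $\tau$-function of the Drinfeld--Sokolov hierarchy of $\g$.

There have been several extensions. Liu, Ruan and Zhang \cite{LRZ} obtained the BCFG hierarchies. He, Li, Shen and Webb \cite{HLSW} identified the theory of $(W,G_W)$ with the Saito--Givental theory of the transpose $W^T$ for all invertible $W$ without a chain variable of weight $1/2$. The matrix factorization version of the theory is treated in \cite{HPSV,HL}. Milanov \cite{Mi2} found Hirota equations for the simple elliptic singularities. The integrable systems in all of these works are classical.

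The geometry also produces a quantum integrable system. Buryak \cite{Bu} built a hierarchy from the integrals
\begin{equation}\label{eq:integrals}
\int_{\DR_g(a_0,\dots,a_n)}\lambda_l\,\psi_0^p\,\Lambda^{W,G}_{g,n+1}(\gamma_0,\dots,\gamma_n)
\end{equation}
with $l=g$, where $\DR_g$ is the double ramification cycle. By a theorem of Blot, Lewa\'nski and Shadrin \cite{BLS}, it is equivalent to the hierarchy that governs the total potential. The ADE theorem therefore says that the integrals \eqref{eq:integrals} with $l=g$ generate the Drinfeld--Sokolov Hamiltonians. Buryak and Rossi \cite{BR} showed that the integrals with all $0\le l\le g$ generate commuting \emph{quantum} Hamiltonians. These were computed for $A_1,\dots,A_4$ in \cite{BR,BDGR2} and for $D_4$ in \cite{CR}. To our knowledge they have had no Lie-theoretic description.

Lie theory has its own quantization of the Drinfeld--Sokolov hierarchy: the integrals of motion of Feigin and Frenkel \cite{FF} in the $W$-algebra $\WW(\g)$. It quantizes the second Poisson structure, while the Buryak--Rossi system quantizes the first. To compare them we use a contraction. Let $b$ be the quantization parameter of $\WW(\g)$. Shift the generator of highest conformal weight by a constant $s$, and let $b\to0$ with $\kappa=bs$ fixed. This gives a vertex algebra $\V(\g)$ over $\C[\kappa]$ and a space $\I(\g)$ of commuting Hamiltonians (Definition~\ref{df:contraction}).

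On the geometric side, let $\bH_{\alpha,p}$ be the Buryak--Rossi Hamiltonians of $\Lambda^{W,G}$, written in vertex algebra ordering (Section~\ref{sec:ham}). They depend on a dispersion parameter $\ve$ and on $\kappa=-i\hbar$. Our first main theorem is the following.

\begin{thm}\label{thm:ADE}
Let $(W,G)$ be a simple pair of type $\g$. Then $\V(\g)$ is isomorphic to the Heisenberg vertex algebra of the state space $\ch_{W,G}$. Under this isomorphism the Hamiltonians $\bH_{\alpha,p}$, taken at $\ve=1$, form a $\C[\kappa]$-basis of $\I(\g)$.
\end{thm}

At $\kappa=0$ this is the theorem of Fan, Jarvis and Ruan in the form recalled above, and we use that case in the proof. The new content is the passage from $\lambda_g$ to every $\lambda_l$.

\begin{crl}\label{crl:integrals}
For a simple pair of type $\g$, all the integrals \eqref{eq:integrals} are obtained by the Buryak--Rossi recursion from one element of $\I(\g)$, of conformal weight $2h+2$. Here $h$ is the Coxeter number.
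\end{crl}

Fan, Jarvis and Ruan ask which hierarchies correspond to singularities of central charge $\chat\ge1$. Our second main theorem characterizes the hierarchy, together with its quantization, for every value of $\chat$. A \emph{quantum deformation} of a principal hierarchy is a commuting deformation of its Hamiltonians which is homogeneous and satisfies the string equation (Definition~\ref{df:qdef}). The parts of \eqref{eq:integrals} of top degree $2g$ in the $a_i$ give one, denoted $\bH^{\rm top}$.

\begin{thm}\label{thm:general}
Let $W$ be an invertible polynomial without a chain variable of weight $1/2$. Every quantum deformation of the principal hierarchy of the Saito Frobenius manifold of $W^T$ mirror to $(W,G_W)$ is obtained from $\bH^{\rm top}$ by a substitution $\ve^2\mapsto c_0\ve^2$, with $c_0\in\C$, followed by a canonical transformation. The same holds for classical deformations, that is, at $\kappa=0$.
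\end{thm}

For the matrix factorization theory the restriction on weights can be dropped, by \cite{HPSV}. The uniqueness theorems of Dubrovin, Liu and Zhang \cite{DZ,DLZ} for classical hierarchies assume a second Hamiltonian structure. Theorem~\ref{thm:general} assumes no second structure, no $\tau$-symmetry and no Virasoro symmetry.

We do not construct a $W$-algebra for $\chat\ge1$. In that range our result is the characterization above, and it concerns only the top-degree parts of the integrals. Theories that are nowhere semisimple are outside the reach of our method.

\subsection{Organization of the paper}
Section~\ref{sec:hier} sets up the quantum hierarchy of a singularity. Section~\ref{sec:recon} proves a vanishing theorem for deformations of a semisimple principal hierarchy and deduces Theorem~\ref{thm:general}. Section~\ref{sec:ADE} constructs the contraction and proves Theorem~\ref{thm:ADE} and its corollary.

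\section{The quantum hierarchy of a singularity}\label{sec:hier}

Throughout, $(W,G)$ is a simple pair or a pair as in Theorem~\ref{thm:general}. Choose a homogeneous basis $e_1,\dots,e_\mu$ of $\ch=\ch_{W,G}$, with $e_1$ the unit and with complex degrees $q_1\le\dots\le q_\mu$. Let $t^\alpha$ be the dual coordinates and $\eta=(\ ,\ )$ the pairing. By \cite{FJR,FFJMR,HLSW}, the genus-zero theory is a Saito Frobenius manifold on a small ball $U\subset\ch$ about $0$. It is semisimple off a hypersurface, the \emph{caustic}. We write $\bullet$ for its product and $e=\pa/\pa t^1$ for its unit field.

\subsection{Local functionals}

Let $\A=\OO(U)[t^\alpha_k:k\ge1]$, with $t_0^\alpha=t^\alpha$ and $\pa t^\alpha_k=t^\alpha_{k+1}$. The space of local functionals is $\F=\A/(\pa\A+\C)$, and the class of $P$ is written $\int P$. The \emph{degree} counts derivatives, and $\F_d$ is the part of degree $d$. The \emph{Euler weight} is the eigenvalue of $\sum(1-q_\alpha)t^\alpha_k\,\pa/\pa t^\alpha_k$. We give $\ve^2$ the Euler weight $1-\chat$ and $\kappa$ the Euler weight $2-\chat$.

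The Heisenberg vertex algebra has the operator products $t^\alpha(x)t^\beta(y)\sim\kappa\eta^{\alpha\beta}(x-y)^{-2}$. By Wick's theorem, the induced Lie bracket on $\F[[\kappa]]$ is
\begin{equation}\label{eq:wick}
\Big[\int P,\int Q\Big]=\int\Res_{x=y}\exp\Big(\kappa\sum\eta^{\alpha\beta}\,\pa_x^k\pa_y^l\frac1{(x-y)^2}\,\frac{\pa}{\pa t^\alpha_k(x)}\frac{\pa}{\pa t^\beta_l(y)}\Big)P(x)Q(y).
\end{equation}
The term with $\kappa^n$ adds $2n-1$ derivatives. The first term is $\kappa D_P\int Q$, where $D_P$ is the Hamiltonian flow $D_Pt^\alpha=\eta^{\alpha\beta}\pa(\delta P/\delta t^\beta)$. The \emph{Casimirs} $\int t^\alpha$ and the \emph{momentum} $\frac12\int(t,t)$ are central.

\subsection{The Hamiltonians}\label{sec:ham}

Write $t(x)=\sum_a\hat t_ae^{iax}$ with $\hat t_a\in\ch$. Following \cite{BR}, put $\overline G_{\alpha,-1}=\int(e_\alpha,t)$ and, for $p\ge0$,
\[
\overline G_{\alpha,p}=\sum_{g,n,l}\frac{(-1)^g\kappa^{g-l}\ve^{2l}}{n!}\sum_{a_1+\dots+a_n=0}\int_{\DR_g(0,a_1,\dots,a_n)}\lambda_l\,\psi_0^p\,\Lambda^{W,G}_{g,n+1}(e_\alpha,\hat t_{a_1},\dots,\hat t_{a_n}).
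\]
The cycle $\DR_g$ is tautological, and it is a polynomial of degree at most $2g$ in the $a_i$ (see \cite{JPPZ,BR}). So $\overline G_{\alpha,p}$ is a local functional. Its coefficients are holomorphic on $U$: the splitting axioms reduce tautological integrals to ancestor correlators, and these are holomorphic by \cite{Mi1}.

Buryak and Rossi prove that the normally ordered operators $\overline G_{\alpha,p}$ commute and that $e\,\overline G_{\alpha,p}=\overline G_{\alpha,p-1}$. Their commutator is, up to a constant factor, \eqref{eq:wick} with $(x-y)^{-2}$ replaced by the propagator $1/(4\sin^2\frac{x-y}2)$ of the circle. The difference $\varrho(x,y)=1/(4\sin^2\frac{x-y}2)-(x-y)^{-2}$ is regular at $x=y$. Hence Wick's theorem shows that the two brackets are intertwined by $\exp(\kappa\Delta)$, where
\[
\Delta=\frac12\sum\eta^{\alpha\beta}\,\big(\pa_x^k\pa_y^l\varrho\big)\big|_{x=y}\,\frac{\pa^2}{\pa t^\alpha_k\,\pa t^\beta_l}.
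\]
This is the usual change of ordering between the cylinder and the plane; compare \cite{Zhu}, and \cite{IR} for KdV. We put
\[
\bH_{\alpha,p}=\exp(-\kappa\Delta)\,\overline G_{\alpha,p}.
\]
These functionals commute for \eqref{eq:wick} and satisfy $e\bH_{\alpha,p}=\bH_{\alpha,p-1}$. The dimension axiom of FJRW theory and the bound on $\DR_g$ give two further properties.
\begin{itemize}
\item[(H1)] $\bH_{\alpha,p}$ has Euler weight $p+q_\alpha+2-\chat$.
\item[(H2)] The coefficient of $\kappa^k\ve^{2l}$ in $\bH_{\alpha,p}$ has degree at most $2k+2l$.
\end{itemize}
At $\kappa=0$ we get Buryak's Hamiltonians $\bar g_{\alpha,p}$. At $\kappa=\ve=0$ we get the Hamiltonians $\int\theta_{\alpha,p}(t)$ of the principal hierarchy. They satisfy
\begin{equation}\label{eq:hess}
\theta_{\alpha,-1}=(e_\alpha,t),\qquad\Hess\theta_{\alpha,p}=(\nabla\theta_{\alpha,p-1})\bullet .
\end{equation}

\begin{df}\label{df:qdef}
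A \emph{quantum deformation} is a commuting family $\bK_{\alpha,p}\in\F[[\ve^2,\kappa]]$ such that
\begin{enumerate}
\item $\bK_{\alpha,p}=\int\theta_{\alpha,p}$ at $\ve=\kappa=0$;
\item $\bK_{\alpha,p}$ has Euler weight $p+q_\alpha+2-\chat$, and its coefficient of $\kappa^k\ve^{2l}$ lies in $\F_{2k+2l}$;
\item $e\bK_{\alpha,p}=\bK_{\alpha,p-1}$, where $\bK_{\alpha,-2}=0$.
\end{enumerate}
A \emph{canonical transformation} is an automorphism $\exp(\kappa^{-1}\ad X)$, where $X=\sum_{k+l\ge1}\kappa^k\ve^{2l}X_{k,l}$ has Euler weight $2-\chat$, $X_{k,l}\in\F_{2k+2l-1}$, and $eX=0$.
\end{df}

Canonical transformations preserve the set of quantum deformations. Let $\bH^{\rm top}_{\alpha,p}$ be the sum of the terms for which equality holds in (H2). These terms are not affected by $\exp(-\kappa\Delta)$. Since \eqref{eq:wick} is homogeneous, $\bH^{\rm top}$ is a quantum deformation.

\section{Reconstruction theorem}\label{sec:recon}

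\subsection{Cocycles}

Let $\Theta$ be the span of the $\theta_{\alpha,p}$. A \emph{cocycle of degree $d$} is a linear map $c:\Theta\to\F_d$ with
\[
D_\theta\,c(\tilde\theta)=D_{\tilde\theta}\,c(\theta)\qquad\text{for all }\theta,\tilde\theta\in\Theta.
\]
It is a \emph{coboundary} if $c(\theta)=D_\theta X$ for some $X\in\F_{d-1}$. It is \emph{invariant} if $e\,c(\theta)=c(e\theta)$, constants being ignored. It has \emph{weight $\nu$} if it raises Euler weights by $\nu$. The goal of this section is the following result.

\begin{thm}\label{thm:vanishing}
Let $c$ be an invariant cocycle of degree $d\ge2$ and weight $\nu<d\chat/2-1$. Then $c(\theta)=D_\theta X$ for a unique $X\in\F_{d-1}$. Moreover $eX=0$, and $X$ has Euler weight $\nu+2-\chat$.
\end{thm}

We first work in a small polydisc about a semisimple point $u^0$. Let $u_1,\dots,u_\mu$ be the canonical coordinates, which have Euler weight $1$. Put $\pa_i=\pa/\pa u_i$ and $L_i=(\pa_i,\pa_i)^{1/2}$, so that $L_i$ has Euler weight $-\chat/2$. Let $v_i^\theta$ be the eigenvalues of $\Hess\theta$. It is standard that
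\begin{equation}\label{eq:tsarev}
D_\theta u_i=v_i^\theta u_i',\qquad \pa_jv_i^\theta=(v_j^\theta-v_i^\theta)\,\pa_j\log L_i\quad(j\ne i),
\end{equation}
where a prime denotes $\pa$. By \eqref{eq:hess}, the series $\sum_mz^m\nabla\theta_{\alpha,m-1}$ form a fundamental solution of $\pa_aY=z\,a\bullet Y$. Normalizing this solution at $u^0$, we find elements $\theta^{i,m}\in\Theta$, $m\ge0$, whose velocities are
\begin{equation}\label{eq:basis}
v_k=\delta_{ik}(u_i-u_i^0)^m+O(|u-u^0|^{m+1}).
\end{equation}

\subsection{Simple waves}

The \emph{length} of a monomial is its number of factors $u_i^{(k)}$ with $k\ge1$, and we call $i$ the \emph{color} of such a factor. We have $\pa=\pa^0+\sum u_i'\pa_i$, where $\pa^0$ is $\OO$-linear, preserves length, and is injective in positive length. So for $d\ge2$ a choice of monomial representatives identifies $\F_d$ locally with $\OO\otimes B_d$, where
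\[
B=\C[u_i^{(k)}:k\ge1]/\im\pa^0 .
\]
The part of least length of a functional is its \emph{leading term}; it does not depend on the choice.

Setting the derivatives of all $u_j$, $j\neq i$, equal to zero commutes with the flows. This gives a \emph{restriction} $r_i:\F\to\F^{(i)}$ to the functionals of the single field $u=u_i$, with the other $u_j$ as parameters. Define $B^{(i)}$ accordingly. Locally $\F^{(i)}_1=0$.

If $X\in\F_d^{(i)}$ has leading term $C$, of length $N$, then
\begin{equation}\label{eq:lead}
D_\theta X=\pa_iv_i^\theta\cdot Q(C)+(\text{length}>N+1).
\end{equation}
Here $Q:B_d^{(i)}\to B^{(i)}_{d+1}$ is the action of the Hopf flow $\dot u=uu'$, and it raises length by one. To see this, write $D_\theta\int P=\int\big((D_\theta-v_i\pa)P-(\pa v_i)P\big)$ and note that $D_\theta-v_i\pa$ kills $u$.

The next lemma is due to Liu and Zhang \cite{LZ}. We include the short proof.

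\begin{lm}\label{lm:scalar}
A functional of one field which has positive degree and is conserved by the Hopf flow is zero. In particular $Q$ is injective on $B_d^{(i)}$ for $d\ge2$.
\end{lm}

\begin{proof}
Let $D$ be the Hopf flow minus $u\pa$. The variational derivative $\xi$ satisfies $D\xi=0$. We have $Du=0$ and $Du'=(u')^2$. For $k\ge2$, $Du^{(k)}$ is $(k+1)u'u^{(k)}$ plus a polynomial in lower derivatives. So $D$ multiplies the lexicographically highest monomial of $\xi$ by a positive multiple of $u'$. Hence $\xi=0$.
\end{proof}

Call $\theta$ \emph{regular} at $u^0$ if the $v_i^\theta$ are distinct and all $\pa_iv_i^\theta$ are nonzero there. By \eqref{eq:basis}, such $\theta$ exist.

\begin{lm}\label{lm:inj}
If $\theta$ is regular at $u^0$ and $d\ge1$, then $D_\theta$ is injective on functionals of degree $d$, even with formal coefficients at $u^0$. If $D_\theta X$ is holomorphic at $u^0$, so is $X$. If $D_\theta X$ extends to an element of $\F$, then $\delta X/\delta t$ is meromorphic on a finite branched cover of $U$.
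\end{lm}

\begin{proof}
For $d=1$ we have $X=\int\sum b_iu_i'$ and
\[
D_\theta X=\int\sum_{i<j}(\pa_ib_j-\pa_jb_i)(v_i-v_j)\,u_i'u_j' ,
\]
which determines $X$. Let $d\ge2$. By \eqref{eq:lead} and Lemma~\ref{lm:scalar}, the one-color parts $r_iX$ are recovered from $r_iD_\theta X$ by induction on length. Subtract them. A component of $B$ with colors $i_1,\dots,i_N$ consists of polynomials in momenta $k_1,\dots,k_N$, symmetric within each color, modulo $\sum k_a$. The flow multiplies the leading term by $\sum v_{i_a}k_a$. This form is nonzero modulo $\sum k_a$ when at least two colors occur. So the rest of $X$ is also recovered by induction on length.

The procedure consists of finitely many differentiations and inversions of injective matrices. All its coefficients are meromorphic on the cover of $U$ on which the $u_i$ are single-valued. This proves the last two assertions.
\end{proof}

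\subsection{The invariant of a cocycle}

\begin{prop}\label{prop:transport}
Let $c$ be a cocycle of degree $d\ge2$ such that $r_ic$ is not a coboundary near $u^0$. After subtraction of a coboundary, the part of least length of $r_ic$ is
\[
\theta\longmapsto\pa_iv_i^\theta\cdot C,
\]
where $C$ has some length $N\ge2$ and a nonzero class $[C]\in\OO\otimes(B_d^{(i)}/\im Q)$. The class $L_i^{d-2}[C]$ depends only on $u_i$. If $c$ is invariant, this class is constant. If $c$ also has weight $\nu$, then
\begin{equation}\label{eq:weight}
\nu=N-3+d\chat/2 .
\end{equation}
\end{prop}

For $d=2$ the class $[C]$ plays the role of the central invariant of \cite{DLZ}.

\begin{proof}
\emph{Step 1: the leading term.} Let $N$ be the least length occurring in $r_ic$, and let $C^\theta$ be the part of $r_ic(\theta)$ of that length. We have $N\ge2$, since monomials of length one and degree $d\geq2$ lie in $\im\pa^0$. By \eqref{eq:lead} and Lemma~\ref{lm:scalar}, the cocycle identity gives $\pa_iv_i^{\tilde\theta}C^\theta=\pa_iv_i^\theta C^{\tilde\theta}$. So $C^\theta=\pa_iv_i^\theta\cdot C$. If $C\in\OO\otimes\im Q$, we subtract a coboundary and increase $N$. Since $N\le d$, we reach $[C]\ne0$.

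\emph{Step 2: dependence on $u_j$.} Fix $j\ne i$ and set the derivatives of all other fields equal to zero. Let $\mathfrak j$ be the ideal generated by $u_j',u_j'',\dots$, and work modulo $\mathfrak j^2$. By \eqref{eq:tsarev}, the element $\omega=u_j'/L_j$ satisfies $D_\theta\omega\equiv v_j^\theta\,\pa\omega$.

A functional in $\mathfrak j$ of degree at least $2$ can be written uniquely as $\int\omega\rho$, with $\rho$ free of derivatives of $u_j$. Put $\pi(\int\omega\rho)=\int\rho\in\F^{(i)}$. The map $\pi$ commutes with the flows, because
\[
D_\theta\int\omega\rho=\int\omega\,\big(D_\theta\rho-\pa(v_j^\theta\rho)\big).
\]

Write $c(\theta)=\int P^\theta+\int\omega\rho^\theta$, where $P^\theta$ has length at least $N$ and involves only derivatives of $u_i$. Put $R^\theta=\int\rho^\theta\in\F^{(i)}_{d-1}$ and $\Gamma=\pa_j\log L_i$. Abbreviate $v=v^\theta$ and $\tilde v=v^{\tilde\theta}$. The functional $D_{\tilde\theta}\int P^\theta$ has the density $(D_{\tilde\theta}-\tilde v_i\pa)P^\theta-(\pa\tilde v_i)P^\theta$. By \eqref{eq:tsarev}, this density is
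\[
(\tilde v_j-\tilde v_i)\,u_j'\,\big(\pa_j+(d-1)\Gamma\big)P^\theta
\]
plus terms of three kinds:
\begin{itemize}
\item[(a)] terms $u_j^{(m)}Z$ with $m\ge2$ and $Z$ of length at least $N$;
\item[(b)] terms $u_j'Z$ with $Z$ of length greater than $N$;
\item[(c)] terms of length greater than $N$ without derivatives of $u_j$.
\end{itemize}
Integration by parts shows that $\pi$ sends (a) and (b) to length greater than $N$. After antisymmetrization in $\theta,\tilde\theta$, the terms (c) form the total derivative, in the field $u_i$ alone, of some $Y$ of length greater than $N$. This is because $r_ic$ is a cocycle. They therefore contribute $-\int u_j'\pa_jY$, which is of kind (b).

Differentiating \eqref{eq:tsarev} gives $\pa_j\pa_iv_i=-\Gamma\pa_iv_i+(v_j-v_i)\chi$, with $\chi$ independent of $\theta$. Applying $\pi$ to the cocycle identity, we obtain
\begin{multline}\label{eq:transport}
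D_\theta R^{\tilde\theta}-D_{\tilde\theta}R^\theta\\
\equiv L_j\Big((\tilde v_j-\tilde v_i)\pa_iv_i-(v_j-v_i)\pa_i\tilde v_i\Big)\big(\pa_j+(d-2)\Gamma\big)C
\end{multline}
modulo length greater than $N$.

Fix any point of the polydisc and restrict to the $u_i$-line through it. Use \eqref{eq:basis} at this point to choose $\tilde\theta$ with $\pa_i\tilde v_i=1$ there. Choose $\theta$ with $v_j=1$ there and with $v_i$ vanishing to high order along the line. Then $D_\theta R^{\tilde\theta}$ vanishes to high order. By \eqref{eq:lead}, Lemma~\ref{lm:scalar} and induction on length, so do the components of $R^\theta$ of length less than $N-1$. The number of orders lost is bounded in terms of $d$. The part of length $N$ of \eqref{eq:transport} now shows that $(\pa_j+(d-2)\Gamma)C$ lies in $\im Q$ at the chosen point. For $d=2$ the left side of \eqref{eq:transport} is zero and the conclusion is immediate. Hence $\pa_j(L_i^{d-2}[C])=0$.

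\emph{Step 3: symmetries.} A coboundary which has length at least $N$ has zero class in length $N$, by \eqref{eq:lead} and Lemma~\ref{lm:scalar}. So invariance and homogeneity pass from $c$ to $[C]$. We have $v^{e\theta}=ev^\theta$, $eL_i=0$ and $e=\sum\pa_k$. Thus invariance and Step 2 make $L_i^{d-2}[C]$ constant.

If $\theta$ has Euler weight $m$, then $\pa_iv_i^\theta$ has Euler weight $m-3+\chat$. So $[C]$ has Euler weight $\nu+3-\chat$. On the other hand, $L_i^{2-d}$ times a constant class of length $N$ has Euler weight $N+(d-2)\chat/2$. This gives \eqref{eq:weight}.
\end{proof}

\subsection{Cocycles with trivial restrictions}

\begin{prop}\label{prop:trivial}
Let $c$ be a cocycle of degree $d\ge2$. If every $r_ic$ is a coboundary near every semisimple point, then $c$ is a coboundary on $U$.
\end{prop}

\begin{proof}
\emph{Step 1: the formal solution.} Expand in Taylor series at a semisimple point $u^0$. In this step we also count $u_i-u_i^0$ as a factor of color $i$, and we call the total number of factors the \emph{order}. The one-color parts of $c$ are its restrictions to the coordinate lines through $u^0$. After subtracting a coboundary, we may assume that they vanish.

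By \eqref{eq:basis}, the lowest part of the flow of $\theta^{i,0}$ is multiplication by the total momentum $K_i$ of color $i$. The lowest part of the flow of $\theta^{i,1}$ is the Hopf flow $Q_i$ in color $i$, which raises the order by one.

Let $n$ be the least order occurring in the $c(\theta^{i,0})$, and let $\sigma_i$ be their parts of order $n$. A nonzero functional without one-color parts is not killed by all the $K_i$. So the cocycle identity shows that each $c(\theta^{k,1})$ has order at least $n+1$, and that
\begin{equation}\label{eq:koszul}
K_i\sigma_j=K_j\sigma_i,\qquad Q_k\sigma_i\in\im K_i\qquad\text{for all }i,j,k.
\end{equation}

We claim that $\sigma_i=K_iY$ for some $Y$ independent of $i$. We treat each set of colors separately. If at least three colors occur, their momenta $K_i$ are pairwise coprime modulo the total momentum, and the claim follows from the first relation. If exactly two colors $i,j$ occur, then $K_j=-K_i$. The class of $\sigma_i$ modulo $K_i$ lies in the tensor product of the spaces of functionals of $u_i$ and of $u_j$. By the second relation it is killed by $Q_i$ and by $Q_j$. By Lemma~\ref{lm:scalar} it has degree zero in both factors. Since $d>0$ it vanishes, and the claim follows.

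Subtracting the coboundary of $Y$ raises $n$ and creates no one-color parts. In the limit we get a formal $X$ such that $c(\theta)-D_\theta X$ vanishes for all $\theta=\theta^{i,0}$. For arbitrary $\theta$, the lowest part of $c(\theta)-D_\theta X$ is then killed by all the $K_i$. Hence $c(\theta)=D_\theta X$.

\emph{Step 2: extension to $U$.} By Lemma~\ref{lm:inj}, $X$ converges and is unique. So $\xi=\eta^{-1}\delta X/\delta t$ is single-valued and holomorphic off the caustic, and meromorphic on $U$. For $a\in\ch$ take $\theta\in\Theta$ with $\Hess\theta=a\bullet$. The variational derivative of $D_\theta X=c(\theta)$ shows that $D_\theta\xi-a\bullet\pa\xi$ is holomorphic.

Suppose $\xi$ has a pole along a component $\{\varphi=0\}$ of the caustic, with leading coefficient $\xi_0\ne0$ at a generic point. The highest pole gives
\[
\big(d\varphi(a\bullet t')-d\varphi(t')\,a\bullet\big)\,\xi_0=0 .
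\]
So $d\varphi(a\bullet t')/d\varphi(t')$ is an eigenvalue of $a\bullet$ for generic $t'$, and it is therefore independent of $t'$. Thus $\ker d\varphi$ is an ideal. It contains the unit, because the caustic is invariant under $e$. This contradicts $d\varphi\ne0$. Hence $\xi$ is holomorphic on $U$, and the homotopy formula recovers $X\in\F_{d-1}$ from $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
The bound on $\nu$ is incompatible with \eqref{eq:weight} and $N\ge2$. So all restrictions of $c$ are coboundaries, and Proposition~\ref{prop:trivial} gives $X$. Uniqueness follows from Lemma~\ref{lm:inj}, and it implies the invariance and homogeneity of $X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Suppose two quantum deformations agree at all orders $\kappa^k\ve^{2l}$ with $k+l<g$. Their difference at an order with $k+l=g$ is an invariant cocycle of degree $d=2g$ and weight
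\[
\nu=-k(2-\chat)-l(1-\chat)=d\chat/2-2k-l .
\]
Unless $(k,l)=(0,1)$, Theorem~\ref{thm:vanishing} shows that a canonical transformation removes this difference.

Now consider the coefficient of $\ve^2$ in a quantum deformation. It is itself an invariant cocycle of degree $2$. By Proposition~\ref{prop:transport}, its restrictions are $\theta\mapsto C_i\int\pa_iv_i^\theta\,(u_i')^2$ with constants $C_i$. These constants define a locally constant function on the part of the critical set of the miniversal unfolding that lies over the semisimple locus. The critical set is smooth and connected, so all the $C_i$ are equal.

For FJRW theory the common value is nonzero. Indeed, by \cite{BDGR1}, the $\ve^2$-coefficients of $\bar g_{\alpha,0}$ and $\bar g_{1,1}$ are the Lie derivatives of
\[
-\frac1{48}\int\tr(t'\bullet t'\bullet)=-\frac1{48}\int\sum_i(u_i')^2
\]
along $\pa/\pa t^\alpha$ and $\sum t^\alpha\pa/\pa t^\alpha$, respectively. In each case the vector field is $\sum v_i\pa_i$, with $v_i$ the velocities of the flow. So $C_i=-1/24$.

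We can therefore choose $c_0$ so that, after $\ve^2\mapsto c_0\ve^2$, the restrictions for $\bH^{\rm top}$ agree with those of the given deformation. By Proposition~\ref{prop:trivial}, the difference at order $\ve^2$ is then the coboundary of some $X$. This $X$ is invariant and homogeneous by uniqueness. Induction on $g$ finishes the proof. The classical case is the same argument with $k=0$.\qed

\section{ADE-hierarchies and the quantum Witten conjecture}\label{sec:ADE}

Let $(W,G)$ be a simple pair of type $\g$, with exponents $1=m_1\le\dots\le m_\mu=h-1$. Then $q_\alpha=(m_\alpha-1)/h$ and $\chat=1-2/h$. All variables have positive Euler weight, so the Hamiltonians are polynomial. In this section we use polynomial functionals and set $\ve=1$.

Give $t^\alpha_k$ the \emph{conformal weight} $h(1-q_\alpha)+k$, and give $\kappa$ the conformal weight $h$. The $t^\alpha$ have the conformal weights $m_i+1$, and $t^\mu$ is the only one of conformal weight $2$. By (H1) and (H2), $\bar g_{\alpha,p}$ has conformal weight
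\begin{equation}\label{eq:spin}
(p+1)h+m_\alpha+1 .
\end{equation}
A term of degree $d$ coming from the coefficient of $\kappa^k\ve^{2l}$ in $\bH_{\alpha,p}$ has conformal weight smaller than \eqref{eq:spin} by $2k+2l-d\ge0$.

\subsection{The classical theorem and the integrals of motion}

The classical $W$-algebra is the algebra of differential polynomials in generators $w_1,\dots,w_\mu$ of conformal weights $m_i+1$, with the second Drinfeld--Sokolov bracket. The shift $w_\mu\mapsto w_\mu+s$ changes this bracket by $s$ times the first bracket. We use two known theorems.

\begin{thm}\label{thm:classical}
There is an isomorphism of graded differential algebras between $\C[t^\alpha_k]$ and the classical $W$-algebra. It takes $\eta^{\alpha\beta}\pa$ to the first bracket, for a suitable scaling of $w_\mu$. It takes the $\bar g_{\alpha,p}$ to a basis of the space of Drinfeld--Sokolov Hamiltonians.
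\end{thm}

Indeed, by the ADE theorem \cite{FSZ,FJR,FFJMR}, the Dubrovin--Zhang hierarchy of $\Lambda^{W,G}$ is the Drinfeld--Sokolov hierarchy (see also \cite{LRZ}). By \cite{BLS}, it is related to Buryak's hierarchy by the Miura transformation conjectured in \cite{BDGR1}. This transformation is homogeneous, and hence polynomial.

\begin{thm}[Feigin--Frenkel \cite{FF}]\label{thm:FF}
There is a graded vertex algebra $\WW(\g)$ over $\C[[b]]$, freely generated by elements $w_i$ of conformal weights $m_i+1$, whose classical limit at $b=0$ is the classical $W$-algebra. A homogeneous basis of the Drinfeld--Sokolov Hamiltonians lifts to commuting homogeneous elements $I_{\alpha,p}\in\WW(\g)/\pa\WW(\g)$.
\end{thm}

Here $b$ is the parameter $\beta^2$ of \cite{FF}. The algebra $\WW(\g)$ is the common kernel of the screening operators of $\g$, and the $I_{\alpha,p}$ span the common kernel of those of the affine algebra.

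\subsection{The contraction}

Adjoin a scalar $s$ of conformal weight $h$ and put $\kappa=bs$. Put $\tilde w_\mu=w_\mu-s$, and $\tilde w_i=w_i$ for $i<\mu$. Let $\widetilde\V\subset\WW(\g)[s]$ be the free $\C[[b]][\kappa]$-module spanned by the ordered monomials in the $\tilde w_i$ and their derivatives.

The singular operator product coefficients of two generators are divisible by $b$. They have conformal weight less than $2h$, so they are at most linear in $w_\mu$. Hence they lie in $b\widetilde\V+\kappa\widetilde\V$. It follows that $\widetilde\V$ is a vertex subalgebra. Let $\widetilde\F$ be its quotient by derivatives and constants. Each graded piece of $\widetilde\F$ is a free $\C[[b]]$-module of finite rank.

\begin{df}\label{df:contraction}
Put $\V(\g)=\widetilde\V/b\widetilde\V$. Let $\widetilde\I$ be the intersection of $\widetilde\F$ with the $\C((b))[s]$-span of the $I_{\alpha,p}$. Put $\I(\g)=\widetilde\I/b\widetilde\I\subset\widetilde\F/b\widetilde\F$.
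\end{df}

The elements of $\I(\g)$ commute. Since $\widetilde\I$ is saturated, $\I(\g)$ has the same graded dimension as the free $\C[\kappa]$-module on the $\bar g_{\alpha,p}$.

\begin{lm}\label{lm:heis}
The isomorphism of Theorem~\ref{thm:classical} lifts to an isomorphism from the Heisenberg vertex algebra of $\ch$ over $\C[\kappa]$ to $\V(\g)$.
\end{lm}

\begin{proof}
By construction $\V(\g)/\kappa$ is commutative, and the induced Poisson bracket is the derivative of the second bracket along $w_\mu$. This is the first bracket. Lift the $t^\alpha$ to homogeneous elements of $\V(\g)$. Their operator products are the Heisenberg ones modulo $\kappa^2$. The singular coefficients have conformal weight less than $2h$, so $\kappa^2$ cannot occur. We obtain a graded map of free $\C[\kappa]$-modules which is bijective modulo $\kappa$, and hence bijective.
\end{proof}

From now on we regard $\I(\g)$ as a subspace of $\F[\kappa]$.

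\subsection{A distinguished Hamiltonian}

Write the simple singularity of type $\g$ as follows, with $z_1$ a variable of least weight.
\[
\begin{array}{c|c|c|c|c|c}
\g & A_n & D_n & E_6 & E_7 & E_8\\
\hline
f & z_1^{n+1} & z_1^{n-1}+z_1z_2^2 & z_1^4+z_2^3 & z_1^3z_2+z_2^3 & z_1^5+z_2^3
\end{array}
\]
For $\mu\ge2$ choose $e_2$ to be the class of $z_1$, and let $*$ denote the index $(2,0)$. By homogeneity, the derivative of the miniversal unfolding along $t^2$ is $z_1$ plus a function of $t$. So, up to a common summand, the velocities of $\theta_*$ are the values of $z_1$ at the critical points. For $\g=A_1$ let $*=(1,1)$.

\begin{lm}\label{lm:regular}
The density $\theta_*$ is regular at a generic point.
\end{lm}

\begin{proof}
For $A_1$ its flow is the Hopf flow. Let $\mu\ge2$. Some deformation of $f$ has a critical point of corank one at which $dz_1$ is nonzero on the kernel of the Hessian. Take $f$ itself in type $A$, take $(z_1-1)^{n-1}+z_1z_2^2$ at $(1,0)$ in type $D$, and take $f-3z_2$ at $(0,1)$ in type $E$. The condition is open, so it holds at the $A_2$-point of some generic member of the caustic.

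Near that point the unfolding has the normal form $\zeta^3/3-a\zeta+a_0$, up to a square, and $a,a_0,u_3,\dots,u_\mu$ are coordinates on the base. We have
\[
u_{1,2}=a_0\mp\tfrac23a^{3/2},\qquad\pa_1=\tfrac12\pa_{a_0}-\tfrac12a^{-1/2}\pa_a,\qquad v_{1,2}=\gamma_0\pm\gamma_1a^{1/2},
\]
with $\gamma_0,\gamma_1$ holomorphic and $\gamma_1\ne0$. Thus $v_1\not\equiv v_2$, and $\pa_1v_1$ has a pole at $a=0$.

The monodromy group of the critical points is transitive and is generated by transpositions. It is therefore the full symmetric group. So the same conclusions hold for all indices.
\end{proof}

\begin{lm}\label{lm:central}
The polynomial functionals killed by $D_{\theta_*}$ are the $\int\theta$ with $\theta\in\Theta$. Those which Poisson commute with $\bar g_*$ are the linear combinations of the $\bar g_{\alpha,p}$.
\end{lm}

\begin{proof}
By Lemmas~\ref{lm:inj} and \ref{lm:regular}, a functional killed by $D_{\theta_*}$ has the form $\int P(t)$. Its Hessian commutes with $\Hess\theta_*$, so it is a multiplication operator. Applying it to the unit gives $\Hess P=(\nabla eP)\bullet$. The polynomial $eP$ satisfies the same equation. By induction on the degree in $t^1$, we can subtract an element of $\Theta$ so that $eP$ is constant. Then $P$ is linear, which proves the first assertion.

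For the second, apply the first to the part of least degree. Subtract the corresponding combination of the $\bar g_{\alpha,p}$. The remainder has no part of degree zero, so it vanishes by the first assertion again.
\end{proof}

\begin{prop}\label{prop:lift}
Every $\bar g_{\alpha,p}$ has a homogeneous lift $\bK_{\alpha,p}\in\I(\g)$. These lifts form a $\C[\kappa]$-basis of $\I(\g)$, and $\I(\g)$ is the centralizer of $\bK_*$ among polynomial functionals.
\end{prop}

\begin{proof}
We first lift $\bar g_*$. Let $\mu\ge2$. The conformal weight of $I_*$ is $h+m_2+1\le2h$. So, modulo constants, $I_*=I^{(0)}+sI^{(1)}$, where $I^{(0)}$ and $I^{(1)}$ are polynomials in the $\tilde w_i$ and their derivatives over $\C[[b]]$.

Modulo $b$ we have $I^{(1)}=\pa\bar g_*/\pa w_\mu$. By homogeneity $\pa/\pa w_\mu$ is a multiple of $e$. Hence $I^{(1)}\equiv\gamma\,\bar g_{2,-1}$ modulo $b$ for some $\gamma\in\C$. Therefore
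\[
I_*-\gamma sI_{2,-1}\in I^{(0)}+\kappa\widetilde\F ,
\]
and the class of this element is a lift $\bK_*$.

For $A_1$ we have $I_*=I^{(0)}+sI^{(1)}+s^2I^{(2)}$. Here $I^{(1)}$ and $I^{(2)}$ are multiples of $\int\tilde w_1\tilde w_1$ and $\int\tilde w_1$. Both lie in the $\C[[b]][s]$-span of $I_{1,0}$ and $I_{1,-1}$, so $I^{(0)}$ gives $\bK_*$.

Let $Z$ be the centralizer of $\bK_*$. By Lemma~\ref{lm:central}, $Z/\kappa Z$ embeds in the span of the $\bar g_{\alpha,p}$. So the graded dimension of $Z$ is at most that of $\I(\g)$. Since $\I(\g)\subset Z$, the two spaces are equal and the embedding is onto.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ADE}}

We will show that $\bH_*-\bK_*$ is central. Then every $\bH_{\alpha,p}$ commutes with $\bK_*$, and so lies in $\I(\g)$ by Proposition~\ref{prop:lift}. It differs from $\bK_{\alpha,p}$ by a $\C[\kappa]$-combination of the $\bK_{\beta,q}$ of smaller conformal weight. Hence the $\bH_{\alpha,p}$ form a basis. Together with Lemma~\ref{lm:heis}, this proves the theorem.

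For $A_1$, the coefficients of the powers of $\kappa$ in $\bH_*-\bK_*$ have conformal weight at most $4$. They are combinations of the Casimir and the momentum, so they are central.

Let $\mu\ge2$. For an index $A=(\alpha,p)$, let $c_A$ be the coefficient of $\kappa$ in $\bH_A-\bK_A$. The coefficient of $\kappa^2$ in the two sets of commutation relations gives
\begin{equation}\label{eq:disp}
D_{\bar g_A}c_B=D_{\bar g_B}c_A .
\end{equation}
By \eqref{eq:spin}, $\bH_*-\bK_*=\kappa c_*$, and $c_*$ has conformal weight at most $m_2+1$. After removing Casimirs, which does not affect \eqref{eq:disp}, we may therefore assume that $c_*$ is a functional of $t^\mu$ alone with no linear term. In type $A$ we have $m_2=2$, so $c_*=0$ and we are done.

Suppose that $\g$ has type $D$ or $E$ and that $c_*\ne0$. Equation \eqref{eq:disp} is graded. So we may assume that for some $j\ge0$ each $c_A$ is homogeneous, of conformal weight $h+j$ less than that of $\bar g_A$.

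Let $d$ be the least degree occurring in $c_*$. Then $d\ne1$, since $c_*$ involves only one field. For $A\ne*$, subtract from $c_A$ a combination of the $\bar g_B$ so that either $c_A=0$ or its part of least degree is not killed by $D_{\theta_*}$. This is possible by Lemma~\ref{lm:central}, and it preserves \eqref{eq:disp}. Taking $B=*$ in \eqref{eq:disp}, we see that no $c_A$ has terms of degree less than $d$. So the parts of degree $d$ form a cocycle $c$ with $c(\theta_*)\ne0$. Its weight is
\[
\nu=-(h+j+d)/h .
\]

\paragraph{\underline{Case of $d\ge2$}}
By Lemmas~\ref{lm:inj} and \ref{lm:regular}, a cocycle of degree $d$ vanishes on Casimirs and is determined by its value on $\theta_*$. The cocycle $\theta\mapsto e\,c(\theta)-c(e\theta)$ vanishes on $\theta_*$, so $c$ is invariant. Since $\nu<-1$, Theorem~\ref{thm:vanishing} shows that $c$ is the coboundary of some $X$ of positive degree and of Euler weight
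\[
\nu+2-\chat=(2-j-d)/h\le0 .
\]
All variables have positive Euler weight, so $X=0$. This contradicts $c(\theta_*)\ne0$.

\paragraph{\underline{Case of $d=0$}}
Now $c(\theta_*)=\int P(t^\mu)$, where $P$ is a nonzero monomial of degree at least $2$. In degree zero the cocycle identity reads
\begin{equation}\label{eq:comm}
[\Hess\theta_*,\Hess c(\theta)]=[\Hess\theta,\Hess P].
\end{equation}
Consider the following deformations of $f$, with generic $\gamma,\gamma'\in\C$:
\[
\begin{array}{ll}
D_n:& f-z_1+\gamma z_1^{n-2},\\
E_6:& f-3z_2+\gamma'z_1^2+\gamma z_1^2z_2,\\
E_7:& f-3z_2+\gamma'z_1^2+\gamma z_1(z_2^2-1),\\
E_8:& f-3z_2+\gamma'z_1^2+\gamma z_1^3z_2 .
\end{array}
\]
In each case $\gamma$ is the coefficient of the socle monomial, so $t^\mu\ne0$. Each deformation has nondegenerate critical points at $(0,1)$ and $(0,-1)$. Let $\pi_+$ and $\pi_-$ be their idempotents.

The coordinate $z_1$ takes the same value at these two points. So the matrix element of the left side of \eqref{eq:comm} between $\pi_+$ and $\pi_-$ is zero. Choose $\theta$ in the span of the $\theta_{\alpha,0}$ with $\Hess\theta=\pi_+\bullet$ at this point of the base. The same matrix element of the right side is
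\[
P''(t^\mu)\,dt^\mu(\pi_+)\,dt^\mu(\pi_-).
\]
Now $dt^\mu(\pi_\pm)$ is a nonzero multiple of $(e_1,\pi_\pm)=(\pi_\pm,\pi_\pm)\ne0$. So this matrix element is nonzero, which is a contradiction.

Hence $c_*=0$, and Theorem~\ref{thm:ADE} is proved.\qed

\subsection{Proof of Corollary~\ref{crl:integrals}}

By Theorem~\ref{thm:ADE} and \eqref{eq:spin}, $\bH_{1,1}$ differs from $\bK_{1,1}$ by a multiple of $\kappa\int(t,t)$ and by Casimirs. By (H2), the terms of $\bH_{1,1}$ that contain $\kappa$ and no derivatives have conformal weight less than $2h+2$. Thus, modulo Casimirs, $\bH_{1,1}$ is the unique homogeneous lift of $\bar g_{1,1}$ to $\I(\g)$ whose coefficient of $\kappa$ has no derivative-free terms.

Restore $\ve$ using (H1), and apply $\exp(\kappa\Delta)$. This gives $\overline G_{1,1}$ modulo Casimirs.

The integrals \eqref{eq:integrals} are the Fourier coefficients of the Hamiltonian densities $G_{\alpha,p}$ of \cite{BR}. By that paper, these densities are determined by $G_{\alpha,-1}=(e_\alpha,t)$, by $eG_{\alpha,p+1}=G_{\alpha,p}$, and by
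\[
\pa\Big(\ve\pa_\ve+2\hbar\pa_\hbar+\sum t^\beta_k\frac{\pa}{\pa t^\beta_k}-1\Big)G_{\alpha,p+1}=\frac1\hbar\,[G_{\alpha,p},\overline G_{1,1}],
\]
where the bracket is their commutator. Casimirs commute with all densities, so they do not affect this recursion.\qed

\end{document}
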